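\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{mydef}{Definition}[section]
\theoremstyle{remark}
\newtheorem*{rem}{Remark}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\TT}{\mathbb T}
\newcommand{\cA}{\mathcal A}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cU}{\mathcal U}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\oM}{\overline{\mathcal M}}
\newcommand{\bt}{\mathbf t}
\newcommand{\pp}{\mathsf p}
\newcommand{\dd}{\partial}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Res}{Res}
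\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\tr}{tr}
\let\ge=\geqslant
\let\le=\leqslant

\begin{document}

\title{Witten's Conjecture for Higher Spin Klein Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Closed Klein surfaces correspond to real algebraic curves without real points.
Their moduli spaces are in general non-orientable and have a boundary.
For every odd $m\ge3$ and every genus we construct on these spaces a canonical analogue of Witten's $m$-spin class,
and we compute all its intersection numbers with cotangent line classes.
Their generating function is the higher Airy matrix integral over $\mathfrak{sp}(2N)$ or, up to signs, over $\mathfrak{so}(2N)$.
It is a tau function of the $m$-th Gelfand--Dickey hierarchy.
\end{abstract}

\maketitle

\section{Introduction}

An {\it $m$-spin structure} with twists $a_1,\dots,a_n$ on a Riemann surface with marked points $p_1,\dots,p_n$
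is an $m$-th root of the line bundle $\omega(-\sum a_ip_i)$.
Such roots give rise to a cohomology class on the moduli space of stable curves,
{\it Witten's class} \cite{W,PV,Ch,FJR}.
Witten conjectured that its intersection numbers with the cotangent line classes $\psi_i$
generate the tau function of the $m$-th Gelfand--Dickey hierarchy
that is given by a higher Airy integral over Hermitian matrices \cite{Ko,AvM}.
This was proved by Kontsevich \cite{Ko} for $m=2$ and by Faber, Shadrin and Zvonkine \cite{FSZ} for all~$m$.

A {\it Klein surface} is the quotient of a compact Riemann surface $P$ by an anti-holomorphic involution~$\tau$.
It is {\it closed} if $\tau$ has no fixed points.
If moreover $P$ is connected of genus $g$, then $P/\tau$ is a sphere with $g+1$ crosscaps.
Natanzon and Pratoussevitch \cite{NP} classified and counted the $m$-spin structures on Klein surfaces.
The interest in such structures comes largely from Witten's conjecture,
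so one would like to know whether the conjecture itself extends to Klein surfaces.

There is a candidate for the answer.
Br\'ezin and Hikami \cite{BH1,BH2} expanded the higher Airy integrals over the orthogonal and symplectic Lie algebras for odd~$m$.
They called the coefficients intersection numbers of non-orientable $m$-spin surfaces, but took the expansion as the definition.
A geometric definition meets two obstacles.
The moduli spaces are in general not orientable, and they have a boundary along which a crosscap shrinks to a point.
Their natural volumes are infinite \cite{No}.
Recursions for regularised volumes and for lattice point counts have been found \cite{St,CGGO},
but these quantities are not defined by homology classes.
For oriented surfaces with boundary, $m$-spin intersection numbers have been constructed and computed
in genus zero and one \cite{BCT,TZ}.

In this paper we construct the intersection theory of closed $m$-spin Klein surfaces and solve it,
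for all odd $m\ge3$ and in all genera.
Let $X_{g,n}$ be the compactified moduli space of closed Klein surfaces with $n$ marked points.
\begin{enumerate}[$\bullet$]
\item
We construct canonical classes $\La_{g,n}(e_{a_1},\dots,e_{a_n})\in H_*(X_{g,n};\QQ)$, $0\le a_i\le m-2$.
They factorise at nodes, and for orientable surfaces they are rescaled Witten classes
(Theorem~\ref{thm-class} and Proposition~\ref{prop-doublet}).
\item
We express these classes as explicit sums over graphs (Theorem~\ref{thm-graphs}).
\item
We prove that the exponential of the generating function of their intersection numbers with the classes $\psi_i$
is the normalised expansion at $Y=Z$ of
\begin{equation}\label{eq-matrix}
  \int_{\mathfrak{sp}(2N)}\exp\frac1{2\hbar}\tr\Big(\frac{Y^{m+1}}{m+1}-YZ^m\Big)\,dY.
\end{equation}
With the weight $-1$ for each crosscap we obtain the integral over $\mathfrak{so}(2N)$ studied in \cite{BH1}
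(Theorem~\ref{thm-main}).
\item
We deduce that this function is a tau function of the $m$-th Gelfand--Dickey hierarchy,
and that non-orientable surfaces contribute only if their number of crosscaps is odd (Theorem~\ref{thm-cor}).
\end{enumerate}
Even values of $m$ and Klein surfaces with boundary are not treated here.

The main new ingredient is the boundary condition.
The Arf function of a real spin structure vanishes on the curve that covers the core of a crosscap \cite{NP}.
So when the crosscap shrinks, the $m$-th power of a spinor $s$ acquires a simple pole at a point~$q$.
The value $s(q)$ lies on one of the $m$ real lines on which $\re\Res_q s^m=0$.
Together these lines bound the sectors $\re\Res_q s^m\ge0$,
and this inequality is exactly what keeps the solution space of Witten's equation compact.
We close up the moduli space by attaching the sectors.

The other ingredients adapt known ideas.
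We use a finite-dimensional form of Witten's equation \cite{W}.
We orient by means of a square root, as Georgieva and Zinger do in real Gromov--Witten theory \cite{GZ}.
Our vanishing argument at Ramond nodes is related to Polishchuk's \cite{Po}.
To compute the class we follow Pandharipande, Pixton and Zvonkine \cite{PPZ,PPZ2} in passing to a semisimple deformation,
and we use Teleman's stratification argument \cite{Te}.
The gluing of local KdV tau functions goes back to Givental \cite{Gi}, see also \cite{ABDKS}.

Section~\ref{sec-moduli} introduces the moduli spaces.
The class is constructed in section~\ref{sec-class} and computed in section~\ref{sec-graphs}.
The intersection numbers are determined in section~\ref{sec-numbers}.

\section{Moduli Spaces of Closed Klein Surfaces}\label{sec-moduli}

Homology groups have coefficients in $\QQ$ or $\CC$.
Points of orbifolds are counted with the inverse order of their automorphism groups.

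\subsection{Stable Klein Surfaces}

\begin{mydef}
A {\it stable closed Klein surface} of genus $g$ with $n\ge1$ markings is a tuple $(P,\tau,p_1,\dots,p_n)$.
Here $P$ is a compact nodal curve with $\chi(\mathcal O_P)=1-g$,
and $\tau$ is an anti-holomorphic involution with finitely many fixed points and connected quotient.
The $2n$ points $p_i$ and $\bar p_i=\tau p_i$ are smooth and distinct, and they make $P$ stable.
We denote the moduli space by $X_{g,n}$.
\end{mydef}

A fixed point of $\tau$ is a node whose branches are exchanged. We call it a {\it crosscap node}.
Its real deformations are $xy=-t$ with $\tau(x,y)=(\bar y,\bar x)$, and they are closed for $t\ge0$.
All other nodes come in conjugate pairs, and each pair has one complex smoothing parameter.
Thus $X_{g,n}$ is a compact orbifold with corners of dimension $3g-3+2n$.
The {\it codegree} of a homology class is the dimension of the space minus the degree of the class.

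If $P$ is disconnected, then it consists of two conjugate {\it sheets} of genus $h$, and $g=2h-1$.
We call $P$ a {\it doublet}.
The doublets form $2^{n-1}$ copies of $\oM_{h,n}$, one for each distribution of the markings between the sheets.
The connected curves form a connected orbifold (see \cite{N}) with non-empty boundary.
It has no homology in codegree~$0$.

Let $\psi_i$ be the first Chern class of the cotangent line at $p_i$. We will use the following maps:
\begin{enumerate}[$\bullet$]
\item The {\it flip} $\iota_i$ replaces $p_i$ with $\bar p_i$. It changes the sign of $\psi_i$.
\item The map $\pi:X_{g,n+k}\to X_{g,n}$ forgets the last $k$ markings.
\item The map $\ve:X_{g-k,n+k}\to X_{g,n}$ glues each of the last $k$ markings to its conjugate.
\item The {\it gluing maps} $\xi$ from $X_{g-2,n+2}$ or $X_{g',n'+1}\times X_{g'',n''+1}$ to $X_{g,n}$
identify two markings $p',p''$ and also their conjugates. In the second case $g=g'+g''+1$.
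\end{enumerate}
Locally $\xi$ is the inclusion of the zero set of the smoothing parameter $t\in\CC$ of the node $p'=p''$.
The cap product with the Thom class pulled back by $t$ defines a Gysin map~$\xi^!$.
It is defined for every space over $X_{g,n}$ and commutes with proper push-forward.
The normal bundle of $\xi$ has Euler class $-\psi'-\psi''$.

\subsection{Klein Field Theories}

Let $V$ be a complex vector space with a non-degenerate symmetric form $\eta$
and an involution $\theta$ such that $\eta(\theta u,\theta v)=-\eta(u,v)$.
On $V[[\psi]]$ we put $(\Theta v)(\psi)=\theta v(-\psi)$. A vector is {\it invariant} if it is fixed by $\Theta$.

\begin{mydef}
A {\it Klein field theory} is a system of $S_n$-equivariant linear maps
$\La_{g,n}:V^{\otimes n}\to H_{\rm even}(X_{g,n})$ such that
\begin{enumerate}[(i)]
\item $\iota_{i*}\La(\dots,v_i,\dots)=\La(\dots,\theta v_i,\dots)$,
\item $\xi^!\La_{g,n}$ equals $\La_{g-2,n+2}$ or $\La_{g',n'+1}\times\La_{g'',n''+1}$ respectively,
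with $\eta^{-1}$ inserted at $p',p''$.
\end{enumerate}
\end{mydef}

We allow insertions from $V[[\psi]]$, where $\psi$ acts in the $i$-th argument as the cap product with $\psi_i$.
Then (i) holds with $\Theta$ in place of $\theta$. The {\it intersection numbers} are
\[
  \langle v_1,\dots,v_n\rangle_g=2^{-n}\deg\La_{g,n}(v_1,\dots,v_n).
\]
They depend only on the invariant parts of the $v_i$.
On the doublets with all markings on one sheet, $\La$ is Poincar\'e dual to a cohomological field theory.
We call it the {\it orientable part} of $\La$. By (i) it determines $\La$ on all doublets.

Let $T,f\in V[[\psi]]$ be invariant.
Let $R=1+O(\psi)$ be a series of endomorphisms that commutes with $\Theta$ and satisfies $R(\psi)R^*(-\psi)=1$. Put
\[
  E=\frac{\eta^{-1}-(R^{-1}(\psi')\otimes R^{-1}(\psi''))\,\eta^{-1}}{\psi'+\psi''}.
\]
For $v=(v_1,\dots,v_n)$ we define
\begin{align*}
  (T\La)_{g,n}(v)&=\sum_k\frac1{2^kk!}\,\pi_*\La_{g,n+k}(v,T,\dots,T),\\
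  (C_f\La)_{g,n}(v)&=\sum_k\frac1{2^kk!}\,\ve_*\La_{g-k,n+k}(v,f,\dots,f),\\
  (R\La)_{g,n}(v)&=\sum_\Gamma\frac1{2^{e(\Gamma)}|\Aut\Gamma|}\,\xi_{\Gamma*}\prod_{x}\La_{g_x,n_x}.
\end{align*}
We use the first sum only when it is finite.
The last sum is over the graphs $\Gamma$ that describe iterated gluing maps $\xi_\Gamma:\prod_xX_{g_x,n_x}\to X_{g,n}$.
We insert $R^{-1}v_i$ at the legs and $E$ at each of the $e(\Gamma)$ edges.

\begin{lem}\label{lem-operations}
These three operations preserve Klein field theories.
On the orientable part, $T$ and $R$ are the usual translation and $R$-matrix actions {\rm\cite{PPZ}}, and $C_f$ is the identity.
\end{lem}

\begin{proof}
Property (i) and the last assertion follow from the definitions. We check~(ii).

The pre-image of a node under stabilisation is a chain of nodes, and its smoothing parameter is the product of theirs.
Hence $\xi^!\pi_*$ is the sum of the maps $\pi_*\xi^!$ over all distributions of the forgotten markings.
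The same formula holds for $\ve$, which is transverse to $\xi$. This settles $T$ and $C_f$.

The sum $R\La$ is a push-forward from the orbifold of surfaces with a chosen set of conjugate pairs of nodes.
The pair created by $\xi$ is either not chosen or chosen.
In the first case the intersection is transverse and we obtain the insertion $\eta^{-1}$.
In the second case we obtain $(-\psi'-\psi'')E$, since $E$ is fixed by $\Theta\otimes\Theta$.
The sum is $(R^{-1}\otimes R^{-1})\eta^{-1}$, as required.
\end{proof}

\section{Witten's Class for Klein Surfaces}\label{sec-class}

From now on $m\ge3$ is odd, $V$ has the basis $e_0,\dots,e_{m-2}$, and
\[
  \eta(e_a,e_b)=\frac1m\,\delta_{a+b,m-2},\qquad\theta e_a=(-1)^{a+1}e_a.
\]

\subsection{Spin Structures at Crosscap Nodes}

\begin{mydef}
Let $a=(a_1,\dots,a_n)$ with $-1\le a_i\le m-2$.
An {\it $m$-spin structure} on a stable closed Klein surface is a line bundle $L$ with an isomorphism
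\[
  L^m\cong\omega_P\Big(-\sum a_i(p_i+\bar p_i)\Big)
\]
and an anti-linear involution over $\tau$ that induces $\alpha\mapsto\overline{\tau^*\alpha}$ on differentials.
As in \cite{AJ}, a node may carry a cyclic orbifold group that acts faithfully on $L$.
It is a {\it Ramond node} if this group is trivial.
\end{mydef}

The moduli space $S_{g,a}$ is the part of the real locus of the space of spin curves \cite{AJ} that lies over $X_{g,n}$.
It is a compact orbifold with corners. We put
\[
  D=-\chi(L)=\frac{(m-2)(g-1)+2\sum a_i}m.
\]
If $S_{g,a}$ is not empty, then $D$ is an integer and $D\equiv g-1\pmod2$.
Sections, forms and cohomology classes are {\it real} if the involution fixes them.
We write $H^i$ and $R\Gamma$ for the real parts of the cohomology.

If we cut a node, then the twists at its two branches add up to $m-2$ modulo~$m$.
They are both $-1$ exactly at a Ramond node.
At a crosscap node the two twists are equal, and $m$ is odd, so it is a Ramond node.
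Let $q,\bar q$ be its branches.
There are $m$ ways to glue $L_q$ to $L_{\bar q}$ so that the residues of $m$-th powers are opposite.
Composing a gluing with the real structure we obtain a reflection of the plane~$L_q$.
Real sections on the glued curve take their value at $q$ in the mirror $l$ of this reflection.
This gives a bijection between the gluings and the $m$ real lines that make up the set
\[
  \{s\in L_q\mid\re\Res_qs^m=0\}.
\]
The derivative of $\re\Res_qs^m$ at $s\in l$ in the direction $v$ is $m\re\Res_q(s^{m-1}v)$.
As $m-1$ is even, its sign does not depend on $s\in l\setminus\{0\}$.
We orient $L_q/l$ by the directions $v$ for which it is positive.

\subsection{Orientation}

Consider the virtual vector bundle $\TT=TS_{g,a}+R\Gamma(P,L)$ of even rank $3g-3+2n-D$.
We write $\TT'$ for the corresponding bundle after a conjugate pair of nodes or a crosscap node has been cut.

\begin{lem}\label{lem-orientation}
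The bundles $\TT$ have orientations with the following properties.
\begin{enumerate}[1)]
\item On doublets with all markings on one sheet the orientation is the complex one.
\item The flip $\iota_i$ multiplies the orientation by $(-1)^{a_i+1}$.
\item At a conjugate pair of nodes we have $\TT=\TT'+\mathcal N$, where $\mathcal N$ is the normal line,
or $\TT=\TT'+\mathcal N-L_{p'}$ in the Ramond case.
These identities respect the orientations if $\mathcal N$ and $L_{p'}$ are oriented by the complex structure at the node $p'=p''$.
\item At a crosscap node we have $\TT=\TT'+\RR\dd_t-L_q/l$.
This identity respects the orientations up to a sign which is the same for all $g$, all $a$ and all boundary faces.
\end{enumerate}
\end{lem}

\begin{proof}
Let $K$ be the dual of $\omega_P(\sum(p_i+\bar p_i))$.
The logarithmic tangent bundle of $S_{g,a}$ is $H^1(K)=-R\Gamma(K)$.
It has the same orientation sheaf as the tangent bundle,
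because the two bundles differ only along the boundary and in codimension two.
So we have to orient $R\Gamma(L)-R\Gamma(K)$.

Locally on $S_{g,a}$ choose a real meromorphic section $\sigma$ of $L$
that is invertible at the crosscap nodes and at the general point of every component.
It can be obtained from general real sections of $L\otimes F$ and $F$, where $F$ is a sufficiently ample real line bundle.
Multiplication by $\sigma^{m+1}$ maps $K$ isomorphically to $L$ outside a finite set that contains no fixed point of~$\tau$.
At each point $x$ of this set, the difference of the two stalks $L_x$ and $\sigma^{m+1}K_x$
is a complex virtual vector space~$J_x$. (At an orbifold point we take invariants.)
Choosing one point $x$ in each conjugate pair we obtain
\[
  R\Gamma(L)-R\Gamma(K)=\sum_xJ_x,
\]
and we take the complex orientation of the right-hand side.

Replacing $x$ with $\bar x$ multiplies this orientation by $(-1)^{\dim_\CC J_x}$.
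At an unmarked smooth point $\dim_\CC J_x$ is a multiple of the even number $m+1$.
The same holds at a node, because the total dimension near $x$ does not change when the node is smoothed.
At $p_i$ the dimension is congruent to $a_i+1$ modulo~$2$.
So the orientation is well defined if we always choose $p_i$ rather than $\bar p_i$.
It is continuous in the surface and in $\sigma$, and it is the same for $\sigma$ and $-\sigma$.
On a smooth curve any two choices $\sigma,\sigma'$ can be joined by a segment of non-zero sections,
after replacing $\sigma'$ with $-\sigma'$ if necessary.
Smooth curves are dense, hence the orientation does not depend on $\sigma$.

Properties 1) and 2) are now clear.
Property 3) holds because the normalisation sequences of $K$ and $L$
compare the local terms at the chosen node by complex linear maps.

At a crosscap node these sequences have the quotients $K_q/i\RR\,x\dd_x$ and $L_q/l$, where $x$ is a coordinate at $q$.
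The map $\sigma^{m+1}$ identifies the two sequences near the node,
and the terms $J_x$ are the same before and after cutting.
The class of $x\dd_x$ corresponds to a universal non-zero multiple of $t\dd_t$.
Its image in $L_q$ is $v=(\Res_q\sigma^m)\,\sigma(q)$.
Since $\sigma(q)\in l$, the residue is imaginary, and $\re\Res_q(\sigma^{m-1}v)=(\Res_q\sigma^m)^2<0$.
So $v$ is always a negative vector of $L_q/l$. This proves~4).
\end{proof}

Multiplying all orientations by $(-1)^{g-1}$ preserves 1)--3) and reverses the sign in~4).
We will fix this sign in Lemma~\ref{lem-cycle}.

\subsection{Construction of the Class}

Let $\tilde P$ be $P$ cut at all its crosscap nodes.
Let $\hat S=\hat S_{g,a}$ be the space of stable closed Klein surfaces $P$ with a spin structure on $\tilde P$
that has twist $-1$ at the cuts. In other words, we forget the gluings at the crosscap nodes.
It is a compact orbispace with the following charts.
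Let $I$ be the union of $m$ half-lines with a common end point, one for each gluing.
A point with $k$ crosscap nodes has the chart $O\times I^k$,
where $O$ is the deformation space of the cut spin surface and the half-lines carry the smoothing parameters.
The chart is divided by the automorphism group of the pair formed by $P$ and the spin structure on $\tilde P$.

Let $Q\subset\tilde P$ consist of the branches of the crosscap nodes and of the points $p_i,\bar p_i$ with $a_i=-1$.

\begin{mydef}
An {\it obstruction bundle} is a Hermitian vector bundle $B$ on $\hat S$
with a continuous family of $\RR$-linear maps $j$ from its fibres to the real $L$-valued $(0,1)$-forms.
The forms must be supported away from the nodes and from $Q$, and $j$ must induce surjections onto $H^1(\tilde P,L(-Q))$.
\end{mydef}

Obstruction bundles exist.
By \cite[Theorem 1.1]{Pa}, a compact orbispace has a complex vector bundle
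whose fibres are non-zero multiples of the regular representations of the automorphism groups.
At a given point of $\hat S$, a multiple of this bundle maps equivariantly onto a space of forms that spans $H^1(\tilde P,L(-Q))$.
We extend this map equivariantly over a chart.
It remains surjective on cohomology nearby, since gluing a node replaces $H^1$ with a quotient.
Then we cut it off and take the direct sum over finitely many charts.
The supports can also be chosen to avoid all markings.

\begin{mydef}
Let $Y$ be the space of triples $(x,s,b)$, where $x\in\hat S$, $b\in B_x$, and $s$ is a real section of $L$ over $\tilde P$ such that
\[
  \bar\dd s=j(b),\qquad\re\Res_qs^m\ge0\quad\text{at all branches $q$ of crosscap nodes}.
\]
Sections are topologised by locally uniform convergence away from the nodes.
We define a section $w$ of $B$ over $Y$ by $w(s,b)=b+\alpha(s)$, where
\[
  \big(\alpha(s),b'\big)=-\frac m{2\pi i}\int_{\tilde P}j(b')\wedge s^{m-1}\quad\text{for all }b'\in B_x.
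\]
Here $(\,\cdot\,,\cdot\,)$ is the real part of the metric. The right-hand side is real because $\tau$ reverses the orientation.
\end{mydef}

\begin{lem}\label{lem-positive}
If $w(s,b)=0$ and $\sum_{q\in Q}\Res_qs^m\ge0$, then $s=0$ and $b=0$.
\end{lem}

\begin{proof}
Stokes' theorem gives $(\alpha(s),b)=\sum_{q\in Q}\Res_qs^m\ge0$, since the residues at the remaining nodes cancel.
Together with $b=-\alpha(s)$ this implies $b=\alpha(s)=0$.
Hence $s^{m-1}$ is a holomorphic section of $\omega_{\tilde P}(Q)\otimes L^{-1}$ that annihilates $H^1(\tilde P,L(-Q))$.
It vanishes by Serre duality.
\end{proof}

\begin{lem}\label{lem-cycle}
For one of the two choices of the sign in Lemma~{\rm\ref{lem-orientation}},
the orientations of $\TT$ and $B$ define a fundamental class $[Y]$ in Borel--Moore homology.
\end{lem}

\begin{proof}
In a chart, decide for each crosscap node either to cut it or to use one of its $m$ gluings, with parameter $t\ge0$.
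If $k$ nodes are cut, we obtain a chart of $S_{g-k,(a,-1,\dots,-1)}$.
The solutions $(s,b)$ of $\bar\dd s=j(b)$ on the curves of this chart form a vector bundle~$A$.
Its total space has the tangent bundle $\TT+B$, so it is oriented, and its dimension does not depend on the decisions.
The space $Y$ is the union of the pieces cut out in these total spaces by the $k$ inequalities.

By the surjectivity of $j$, the values of $s$ at the points of $Q$ can be prescribed arbitrarily.
Hence the loci where $s$ vanishes at a crosscap node, or where two faces of a piece meet, have codimension at least two.
A point of a face outside these loci has $\re\Res_qs^m=0$ and $s(q)\ne0$ at one crosscap node.
Then $s(q)$ lies on a unique line $l$, and exactly two pieces meet at this point.
In one of them the node is glued according to $l$ and $t\ge0$. In the other it is cut and $\re\Res_qs^m\ge0$.
By property 4), the two boundary orientations are either always opposite or always equal.
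We choose the sign that makes them opposite.
Then $Y$ is an oriented topological orbifold outside a closed subset of codimension two.
\end{proof}

If $0\le a_i\le m-2$ for all $i$, then $w$ vanishes only on the compact space $\hat S$ by Lemma~\ref{lem-positive}.
Let $e(B,w)$ be the pull-back of the Thom class of $B$ by $w$. It is supported on $\hat S$.

\begin{mydef}
The {\it real Witten class}
\[
  \La_{g,n}(e_{a_1},\dots,e_{a_n})\in H_{3g-3+2n-D}(X_{g,n};\QQ)
\]
is the push-forward of $e(B,w)\cap[Y]\in H_*(\hat S)$.
\end{mydef}

The class $e(B,w)\cap[Y]$ does not depend on the obstruction bundle.
Indeed, given $(B,j)$ and $(B',j')$, consider the homotopy $(B\oplus B',j+rj')$, $0\le r\le1$.
At $r=0$ it replaces $Y$ with the total space of $B'$ over $Y$, and $w$ with $w\oplus\mathrm{id}$, which does not change the class.
At $r=1$ it is symmetric in the two bundles. The same argument works after a base change of $\hat S$.

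\subsection{Properties of the Class}

\begin{thm}\label{thm-class}
The real Witten class is a Klein field theory.
\end{thm}

\begin{proof}
The class has even degree, and (i) follows from Lemma~\ref{lem-orientation}.
To prove (ii) we apply $\xi^!$ to $[Y]$ and consider each pair of twists $(a',a'')$ at $p',p''$ separately.
Let $m'$ be the order of the orbifold group of the node.
The smoothing parameter of the underlying curve is the $m'$-th power of a coordinate on~$\hat S$.
Hence $\xi^![Y]=m'[Y_\xi]$, where $Y_\xi$ is the pull-back of $Y$ to the reduced fibre product $\hat S_\xi$.
Let $\hat S'$ and $Y'$ be the spaces attached to the surfaces cut at this pair of nodes; they are products in the separating case.
The map $\hat S_\xi\to\hat S'$ has degree $m/m'$,
since there are $m$ gluings of the fibres and $m'$ automorphisms of the orbifold node.
We use an obstruction bundle pulled back from $\hat S'$, and a direct sum in the separating case.

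Suppose that $a'+a''=m-2$. Then the sections of $L$ do not change when the node is cut,
so $Y_\xi$ is the pull-back of $Y'$. The orientations agree by Lemma~\ref{lem-orientation}.
The contribution is $m$ times the class of the cut surfaces with $e_{a'}\otimes e_{a''}$ inserted.
The sum over $a'$ is the insertion of $\eta^{-1}$.

Now let $a'=a''=-1$. Consider the function $\rho=\Res_{p'}s^m+\Res_{p''}s^m$ on~$Y'$.
In $L_{p'}\oplus L_{p''}$ the equation $\rho=0$ defines the union of the graphs of the $m$ gluings.
By Lemma~\ref{lem-orientation}, the push-forward of $[Y_\xi]$ to $Y'$
is therefore the cycle $\{\rho=0\}$ with its complex co-orientation.
Up to sign it is the boundary of the chain $\{\rho\in\RR_{\ge0}\}$.
On this chain $w$ vanishes only along $\hat S'$, by Lemma~\ref{lem-positive}.
So the Ramond nodes contribute zero.
\end{proof}

Let $\mathsf W_{h,n}$ be Witten's class on $\oM_{h,n}$, normalised as in \cite{PPZ}.
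It is the unique cohomological field theory with unit that has pure degree $D$ (for $g=2h-1$)
and is given in genus zero by the top Chern class of the dual of the bundle $H^1(L)$, see \cite{PPZ}.

\begin{prop}\label{prop-doublet}
The orientable part of $\La$ is $\Omega_{h,n}=(-1)^{D/2}m^{h-1}\mathsf W_{h,n}$.
\end{prop}

\begin{proof}
Doublets have no crosscap nodes, so $Y$ is a vector bundle over the space of complex spin curves.
Choose $j$ with supports away from the markings.
Adding a marking of twist $0$ does not change the solutions of $\bar\dd s=j(b)$.
So $Y$, $B$ and $w$ are pulled back, and $e_0$ is a unit for $\Omega$.
For $h=0$ there are no holomorphic sections.
The homotopy $b+r\alpha(s)$, $0\le r\le1$, then shows that $\Omega_{0,n}$ is the push-forward of the Euler class of $H^1(L)$
under a map of degree $1/m$.
Thus $(-1)^{D/2}m^{1-h}\Omega_{h,n}$ has the properties that characterise $\mathsf W_{h,n}$.
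\end{proof}

We will need just one non-orientable intersection number.

\begin{lem}\label{lem-plane}
We have $\langle e_1,e_{m-2}\rangle_0=1/(4m)$.
\end{lem}

\begin{proof}
The space $X_{0,2}$ of projective planes with two markings is an interval.
In its interior $L=\mathcal O(-2)$.
At each end point $\tilde P$ is a pair of spheres with $L=\mathcal O(-1)$.
There are no holomorphic sections, so as above we can replace $w$ with $(s,b)\mapsto b$.

Write $[Y]=Y_0+Y_+$, where $Y_+$ consists of the pieces in which the node is cut.
Define $Y_-$ by the opposite inequality, so that $Y_++Y_-$ is the whole of $A$ over the two cut surfaces.
The involution $(s,b)\mapsto(-s,-b)$ preserves $e(B,b)$ and multiplies the orientation of a piece by $(-1)^{\chi(L)}$.
So it maps $[Y]$ to $-Y_0+Y_-$, and
\[
  2\deg\La_{0,2}(e_1,e_{m-2})=\deg\big(e(B,b)\cap(Y_++Y_-)\big).
\]
Over each cut surface the map $A\to B$ is an isomorphism.
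It preserves the orientation by properties 1) and 2) of Lemma~\ref{lem-orientation}, since all twists are odd.
Each cut spin surface has $m$ automorphisms. Hence the right-hand side is $2/m$.
\end{proof}

\section{From Witten's Class to Sums over Graphs}\label{sec-graphs}

\subsection{The Orientable Part}

Let $\La^\la$ be the translation of $\La$ by the invariant vector $\la e_1$.
Each forgotten marking lowers the codegree by $2-2/m$.
So $\La^\la_{g,n}$ is a polynomial in $\la$, and its part of codegree $D$ is $\La_{g,n}$.
The orientable part $\Omega^\la$ was studied in \cite{PPZ2,CCGG}. We derive its description in our normalisation.

Let $\la\ne0$ and
\[
  W(z)=z^m+\la z.
\]
For degree reasons the product with $e_1$ involves only the three-point numbers
and the number $\int\Omega_{0,4}(e_1,e_1,e_{m-2},e_{m-2})=-1/m^2$, which is known from \cite{W,PPZ}.
Hence the Frobenius algebra of $\Omega^\la$ is $V=\CC[z]/(W')$, with $e_a=z^a$ and $(\theta v)(z)=-v(-z)$.
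It is semisimple, and $e_1$ is invertible.
The idempotents $1_c$ correspond to the critical points $c$ of $W$.
We have $\eta(1_c,1_c)=1/W''(c)$ and $\theta1_c=-1_{-c}$.

Let $\omega$ be the part of $\La^\la$ of codegree $0$.
It is a Klein field theory that vanishes on connected curves.
Its orientable part is $\omega_h(v_1,\dots,v_n)=\eta\big((W'')^hv_1\cdots v_n,1\big)$.

Near each $c$ choose a coordinate $\zeta$ with $W=W(c)+\zeta^2/2$, and write $\zeta_z=d\zeta/dz$.
The vectors $\hat1_c=\zeta_z(c)1_c$ are orthonormal.
For a function $\phi$ holomorphic near the critical points, write $\phi\,dz=\sum_k\phi_{c,k}\zeta^kd\zeta$ near $c$ and put
\[
  \cL(\phi)=\sum_{c,d}(2d-1)!!\,\phi_{c,2d}\,\psi^d\,\hat1_c
  =\sum_c\frac{\hat1_c}{\sqrt{2\pi\psi}}\int e^{-(W-W(c))/\psi}\phi\,dz .
\]
The integrals are formal Gaussian integrals at the points $c$. We have
\begin{equation}\label{eq-parts}
  \cL(W'\phi)=\psi\cL(\phi'),\qquad\Theta\cL(\phi(z))=\cL(-\phi(-z)).
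\end{equation}
Define $R$ and $T$ by
\[
  R^{-1}e_a=\cL(z^a),\qquad T=\psi\,(1-\cL(1)).
\]
By \eqref{eq-parts}, $R$ commutes with $\Theta$ and $T$ is invariant.
For $z$ near $c$ and $z'$ near $c'$ let $G_0(z,z')=\log(z-z')$ if $c\ne c'$,
and $G_0(z,z')=\log\frac{z-z'}{\zeta(z)-\zeta(z')}$ if $c=c'$.

\begin{prop}\label{prop-R}
The theories $\La^\la$ and $RT\omega$ have the same orientable part, and $E=(\cL\otimes\cL)(\dd_z\dd_{z'}G_0)$.
\end{prop}

\begin{proof}
The theory $\Omega^\la$ is semisimple and homogeneous.
By Teleman's theorem \cite{Te}, in the form given in \cite{PPZ},
it is obtained from its topological part by the translation $\psi(1-R^{-1}1)$ and the action of $R$,
where $R=\sum R_k\psi^k$ is the unique solution of
\[
  R_0=1,\qquad[R_{k+1},\mathcal E]=(k+\mu)R_k.
\]
Here $\mathcal E$ is the multiplication by $(1-\frac1m)\la z$, and $\mu e_a=(\frac{a+1}m-\frac12)e_a$.
We have $W=\frac1mzW'+(1-\frac1m)\la z$.
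Differentiating the integrals and using \eqref{eq-parts}, we see that our $R$ satisfies
$\psi\dd_\psi R^{-1}=R^{-1}\mu+[R^{-1},\mathcal E]/\psi$. This is equivalent to the recursion.

The formula for $E$ is Eynard's identity \cite{E}. It follows from \eqref{eq-parts} by applying $\cL\otimes\cL$ to
\[
  W'(z)\,\dd_{z'}G_0+W'(z')\,\dd_zG_0=\delta_{c,c'}\,\zeta_z(z)\zeta_z(z')-m\sum_{a+b=m-2}z^a(z')^b.\qedhere
\]
\end{proof}

\subsection{The Non-Orientable Part}

Let $X^\circ_{g,n}\subset X_{g,n}$ be the open set of surfaces without conjugate pairs of nodes.
We will add $M$ {\it auxiliary markings} and insert $e_1$ at each of them.
The resulting classes are invariant under the flips of these markings.
We write $H^{[e]}$ for the invariant part of the Borel--Moore homology in codegree~$e$.

Let $D_k\subset X^\circ_{g,n+M}$ be the locus where there are $k$ crosscap nodes and $\tilde P$ is a doublet.
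These loci are closed and disjoint.
The locus $D_k$ is covered by copies of $\cM_{h,n+M+k}$, where $g=2h-1+k$.
By \cite{Ha,Lo,MW}, the rational cohomology of $\cM_{h,n}$ in degrees at most $d$
is that of the polynomial ring in $\kappa_1,\kappa_2,\dots,\psi_1,\dots,\psi_n$
as soon as $h$ exceeds a bound that depends only on $d$.

\begin{lem}\label{lem-stable}
If $g$ and $M$ are large in terms of $d$, then for all $n\ge0$ and $e\le d$
\[
  H^{[e]}(X^\circ_{g,n+M})=\bigoplus_kH^{[e-k]}(D_k).
\]
In particular such a class is described by polynomials in the classes $\kappa$ and $\psi$,
one for each copy of $\cM_{h,n+M+k}$.
\end{lem}

\begin{proof}
Let $\Sigma$ be a connected non-orientable surface, and let $F_r$ be the space of $r$ ordered distinct points in $\Sigma$.
Then $H^2_c(\Sigma;\QQ)=0$, and $F_{r+1}$ is the complement of $r$ disjoint copies of $F_r$ in $F_r\times\Sigma$.
By induction $H^i_c(F_r;\QQ)=0$ for $i>r$.

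Consider a stratum of $X^\circ_{g,n+M}$ on which $\tilde P$ is connected, and divide it by the auxiliary flips.
Forgetting $M-2$ auxiliary markings makes it a fibre bundle with fibre $F_{M-2}$.
By the Leray spectral sequence its groups $H^{[e]}$ vanish for $e<M-2$.
So the same holds for the complement of the loci $D_k$. The long exact sequence of Borel--Moore homology gives the result.
\end{proof}

\begin{prop}\label{prop-rigid}
We have $\La^\la=R\,C_fT\omega$ for some invariant $f\in V[[\psi]]$.
\end{prop}

\begin{proof}
For every $f$ the two theories agree on doublets and in codegree $0$.
Suppose that they agree in codegrees less than $d$, and let $\Delta$ be their difference in codegree~$d$.
It vanishes on doublets and satisfies (i).
It also satisfies the linearised form of (ii): the class $\xi^!\Delta$ is $\Delta$ in the non-separating case
and $\Delta\times\omega+\omega\times\Delta$ in the separating case, with $\eta^{-1}$ inserted.

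If $d=2r+1$, then adding an invariant vector $u\psi^r$ to $f$ does not affect the lower codegrees,
and it subtracts $\frac12\ve_*\omega(\dots,u\psi^r)$ from $\Delta$.
It suffices to show that $\Delta=0$ after such a correction.

\smallskip
{\it Step 1. We can arrange that $\Delta(v,e_1,\dots,e_1)$ vanishes on $X^\circ_{g,n+M}$ for all $v$ and all large $g$ and $M$.}

Let $\beta_{h,k,M}(v)$ be the polynomial that describes this class
on the copy of $\cM_{h,n+M+k}$ with all points on one sheet.
By (i) these polynomials determine the class. We have $\beta_{h,0,M}=0$.

Split each of $h$, $k$, $M$ and $v$ into two parts, with $h',h'',M',M''$ large.
Let $Z=X^\circ\times X^\circ$ be the corresponding source of a separating gluing map,
and let $Z^*$ be its punctured tubular neighbourhood.
It maps to $X^\circ_{g,n+M}$ by a local homeomorphism, and the restriction of $\Delta$ to $Z^*$ is the pull-back of $\xi^!\Delta$.
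The vanishing proved in Lemma~\ref{lem-stable} applies to the strata of $Z$ and, by the Gysin sequence, to those of $Z^*$.
So we can compare the two classes on the loci where $\tilde P$ is a doublet.
There the cohomology in our range is the polynomial ring in the classes $\kappa'$, $\kappa''$ and $\psi$ of the two factors,
modulo the Euler class $\psi'+\psi''$ of the node. The class $\kappa_i$ restricts to $\kappa_i'+\kappa_i''$.

If $k\ge2$, take $k',k''\ge1$. As $\omega$ vanishes on connected curves, we obtain $\beta_{h,k,M}=0$.
If $k=1$, take $k'=1$ and $k''=0$. We obtain
\begin{equation}\label{eq-beta}
  \beta_{h,1,M}(v',v'')\big|_{\kappa=\kappa'+\kappa''}
  =\sum_c\beta_{h',1,M'}(v',\hat1_c)\;\omega_{h''}(\hat1_c,v'',e_1,\dots,e_1).
\end{equation}
The right-hand side contains neither $\kappa''$ nor the class $\psi_i$ of a marking on the second factor.
Any given marking can be placed there.
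Hence for large $h$ and $M$ the polynomial $\beta_{h,1,M}(v)$ is a multiple of $\psi_q^r$, where $q$ is the crosscap node and $d=2r+1$.
It is zero if $d$ is even.

Now use \eqref{eq-beta} with $v'$ empty and with fixed large $h'$ and $M'$.
Since $W''$ and $e_1$ are invertible in $V$, there is a vector $u$ such that
\[
  \beta_{h,1,M}(v)=\omega_h(v,e_1,\dots,e_1,u)\,\psi_q^r
\]
for all $v$ and all large $h$ and $M$.
Flipping all markings and exchanging $q$ with $\bar q$ maps our copy of $\cM_{h,n+M+1}$ to itself.
Property (i) for $\Delta$ and $\omega$ then shows that $u\psi^r$ is invariant.
The class $\frac12\ve_*\omega(\dots,u\psi^r)$ is described by the same polynomials, so we subtract it.

\smallskip
{\it Step 2. Now $\Delta=0$.}

We follow Teleman \cite{Te}.
Suppose that $\Delta_{g,n}\ne0$, with $\dim X_{g,n}$ minimal. Take $h$ and $M$ large.
Consider smooth doublets of genus $2h-1$ with $M$ auxiliary markings and two further markings.
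Gluing one of the two to the first marking of a surface in $X_{g,n}$ we obtain a locus $Z\subset X_{g+2h,n+M}$.

Cutting a surface at all conjugate pairs of nodes decomposes it into {\it blocks}, which are points of the spaces $X^\circ$.
Let $\cU\subset X_{g+2h,n+M}$ be the set where all auxiliary markings lie on one block, whose type $(g',n')$ satisfies
\[
  g'\ge2h-1,\qquad\dim X_{g',n'}>\dim X_{2h-1,M+2}.
\]
Smoothing a pair of nodes on a block increases this dimension and does not decrease the genus.
Hence $\cU$ and $\cU\cup Z$ are open, and $Z$ is closed in $\cU\cup Z$.

Stratify $\cU$ by $\dim X_{g',n'}$.
Each stratum is covered by products $X^\circ_{g',n'}\times\prod_iX_{g_i,n_i}$.
Counting dimensions we find $\dim X_{g_i,n_i}<\dim X_{g,n}$.
So the Gysin restriction of $\Delta$ to such a product vanishes, by Step~1, minimality and the linearised form of~(ii).
The Euler class of the normal bundle is a product of factors $-\psi'-\psi''$, where $\psi'$ belongs to $X^\circ_{g',n'}$.
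By Lemma~\ref{lem-stable}, multiplication by it is injective as long as the result has codegree at most $d$.

We add the strata one at a time, beginning with the open one.
If $\Delta$ vanishes on the union of the previous strata,
then on the enlarged open set it is the push-forward of an invariant class $\gamma$ on the new stratum.
Its Gysin restriction is the product of $\gamma$ with the Euler class, so $\gamma=0$.
Hence $\Delta$ vanishes on~$\cU$.

It follows in the same way that the Gysin restriction of $\Delta$ to $Z$ is divisible by $\psi'+\psi''$.
On $\cM_{h,M+2}\times X_{g,n}$ this restriction is
\[
  [\cM_{h,M+2}]\times\Delta_{g,n}\big((W'')^he_1^Mv_1,v_2,\dots,v_n\big).
\]
As a polynomial in $\psi'$ it is constant, so it must be zero.
Since $(W'')^he_1^M$ is invertible, we obtain $\Delta_{g,n}=0$, a contradiction.
\end{proof}

\subsection{The Crosscap Vector}

\begin{thm}\label{thm-graphs}
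For $\la\ne0$ we have
\[
  \La^\la=R\,C_fT\omega\quad\text{with}\quad f=\tfrac12\,\cL(1/z).
\]
The real Witten class is the part of codegree $D$ of this sum over graphs.
\end{thm}

\begin{proof}
Take $f$ from Proposition~\ref{prop-rigid}.
For $v\in V[[\psi]]$ and a tuple $u=(u_1,\dots,u_n)$ of odd polynomials in $V$ put
\[
  I(v;u)=\int_{\oM_{0,n+1}}\Omega^\la(v,u_1,\dots,u_n).
\]
A term of $R\,C_fT\omega$ of genus $0$ is a tree of rational doublets with exactly one crosscap node. Hence
\begin{equation}\label{eq-zero}
  \langle u_1,\dots,u_n\rangle^\la_0=\tfrac12\,I(Rf;u).
\end{equation}
An invariant vector $v=\sum v_d\psi^d$ is determined by the numbers $I(v;u)$.
Indeed, for $n=d+2$ the number $I(v;u)$ is $\eta(v_d,u_1\cdots u_n)$ plus terms that involve only $v_0,\dots,v_{d-1}$.
The polynomial $v_d$ has the parity of $d+1$, the products $u_1\cdots u_n$ span the polynomials with the parity of $d$,
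and $\eta$ pairs these two spaces perfectly.

Now let $v=Rf$. We see that its coefficients are rational functions of $\la$.
For degree reasons $\langle e_1,e_b\rangle^\la_0$ does not depend on $\la$ and vanishes for $b\ne m-2$.
So Lemma~\ref{lem-plane} and \eqref{eq-zero} give $e_1v_0=\frac12$.

The derivative of the left-hand side of \eqref{eq-zero} with respect to $\la$ is $\langle u_1,\dots,u_n,e_1\rangle^\la_0$.
The comparison formula for $\psi$ under the forgetful map gives
\[
  \dd_\la\,I(v;u)=I(v;u,e_1)+I\Big(\sum_d(\dd_\la v_d-e_1v_{d+1})\psi^d;u\Big).
\]
So the last term vanishes for all $u$. Its first argument is invariant, hence $e_1v_{d+1}=\dd_\la v_d$. Altogether
\[
  e_1v-\psi\,\dd_\la v=\tfrac12 .
\]
This equation has a unique solution.
The vector $v^*=\frac12R\cL(1/z)$ satisfies $\int e^{-W/\psi}v^*dz=\frac12\int e^{-W/\psi}dz/z$ at every critical point.
Applying $-\psi\dd_\la$ we obtain $\cL(zv^*-\psi\dd_\la v^*)=\cL(\frac12)$.
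As $\cL(W')=0$, we may reduce $zv^*$ modulo $W'$. So $v^*$ solves the equation, and $v=v^*$.
\end{proof}

\section{Intersection Numbers}\label{sec-numbers}

\subsection{Airy Series}

Let $U$ be the primitive of $W$ with $U(0)=0$. For $k\ge0$ put
\[
  \varphi_k(z)=\Big\langle(z+u)^k\exp\frac{U(z+u)-U(z)-W(z)u-W'(z)u^2/2}{\hbar}\Big\rangle ,
\]
where the brackets denote the formal Gaussian average over $u$ with $\langle u^2\rangle=-\hbar/W'(z)$.
This is the normalised expansion of $\int y^ke^{(U(y)-W(z)y)/\hbar}dy$ at the critical point $y=z$.
It is a series $z^k+O(\hbar)$ with coefficients in $\QQ[\la,z,1/W']$.
It has the parity of $k$, and at infinity it is $z^k(1+O(1/z))$.

The same formula for the function $W(z)=z^2/2$ defines the classical Airy series
\[
  \alpha_0(z)=1-\frac{5\hbar}{24z^3}+\cdots,\qquad\alpha_1(z)=z+\frac{7\hbar}{24z^2}+\cdots.
\]
For $t=\sum t_d\psi^d$ let
\begin{gather*}
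  Z_{\rm KW}(t)=\exp\sum_{h,n}\frac{\hbar^{2h-2}}{n!}\int_{\oM_{h,n}}t(\psi_1)\cdots t(\psi_n),\\
  \Xi(t)=\sum_d\frac{t_d\,\zeta^{2d+1}}{(2d+1)!!},\qquad[\zeta]=\sum_d\frac{(2d-1)!!}{\zeta^{2d+1}}\,\psi^d .
\end{gather*}
We use Kontsevich's theorem \cite{Ko} in the form which says that
the Baker--Akhiezer function of $Z_{\rm KW}$ lies in the subspace of Kac and Schwarz \cite{KS}:

\begin{thm}\label{thm-KW}
The series $e^{\Xi(t)/\hbar}Z_{\rm KW}(t-\hbar[\zeta])$ is a linear combination of $\alpha_0(\zeta)$ and $\alpha_1(\zeta)$
with coefficients in $\CC[\zeta^2]((\hbar))[[t_0,t_1,\dots]]$.
\end{thm}

Let $\la\ne0$ and fix a critical point $c$. Here ``odd'' and ``even'' refer to the coordinate $\zeta$ at~$c$.
Write the odd part of $U-zW$ as $-y^3/3$, where $y=y(\zeta)$ is an odd local coordinate. Put
\[
  \cA_c=\CC[[\zeta^2,\hbar]]\,\alpha_0(y)+\CC[[\zeta^2,\hbar]]\,\alpha_1(y)\subset\CC((\zeta))[[\hbar]].
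\]
Modulo $\hbar$ the generators become $1$ and $y$.
Hence the elements of $\cA_c$ are regular modulo~$\hbar$,
and if $\hbar\phi\in\cA_c$ for some $\phi\in\CC((\zeta))[[\hbar]]$, then $\phi\in\cA_c$.

We denote by $s_c\in\CC[[\psi]]$ the coefficient of $\hat1_c$ in a vector $s\in V[[\psi]]$.
Let $T^c=\psi-\psi\cL(1)_c$. Since $d(U-zW)=-z\zeta\,d\zeta$, we have $\Xi(T^c)=(\zeta^3-y^3)/3$.
By the dilaton equation, the summand of the orientable part of $T\omega$ that belongs to $c$ has the partition function
\[
  Z_c(s)=Z_{\rm KW}(T^c+\hbar s)/Z_{\rm KW}(T^c)\in1+\hbar\,\CC[s_0,s_1,\dots][[\hbar]].
\]
This quotient makes sense: as $T^c_0=0$, its coefficients are polynomials in the $s_d$, in $(1-T^c_1)^{-1}$ and in $T^c_2,T^c_3,\dots$

\begin{lem}\label{lem-local}
\begin{enumerate}[1)]
\item The series $\zeta_z^{-1/2}\varphi_k$ belong to $\cA_c$.
\item The series $e^{\Xi(s)}Z_c(s-[\zeta])$ is a linear combination of $\alpha_0(y)$ and $\alpha_1(y)$
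with coefficients in $\CC[s_0,s_1,\dots][[\zeta^2,\hbar]]$.
\end{enumerate}
\end{lem}

\begin{proof}
1) By the theorem of Chester, Friedman and Ursell \cite{CFU}
there is a holomorphic change of variable $v=v(u,x)$ near $(u,x)=(c,W(c))$ such that
\[
  U(u)-xu=v^3/6-A(x)v+A_0(x).
\]
Let $x=W(z)$. Comparing critical values, we can assume that the critical point $u=z$ is $v=y$.
Write $u^kdu$ in terms of $v$.
Repeated division by $v^2/2-A(x)$ and integration by parts reduce it to a combination of $dv$ and $v\,dv$
with coefficients in $\CC[[\zeta^2,\hbar]]$.
Hence $(W')^{-1/2}\varphi_k\in y^{-1/2}\cA_c$.
It remains to note that $W'=\zeta\zeta_z$ and that $y/\zeta$ is an even unit.

2) First treat $T^c_1,T^c_2,\dots$ and $s$ as formal variables, define $y$ by $y^3=\zeta^3-3\,\Xi(T^c)$,
and work in the ring $\CC[\zeta^{\pm1}]((\hbar))[[T^c,s]]$.
By Theorem~\ref{thm-KW} our series is a combination of the two series $e^{(y^3-\zeta^3)/3\hbar}\alpha_i(\zeta)$
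with coefficients in $\CC[\zeta^2]((\hbar))[[T^c,s]]$.
As functions of $\zeta^2/2$, the expressions $\zeta^{-1/2}e^{-\zeta^3/3\hbar}\alpha_i(\zeta)$
are a solution of the Airy equation and a constant multiple of its derivative.
Taylor's formula at the point $y^2/2$ therefore shows that our series is $A\alpha_0(y)+B\alpha_1(y)$
with $A,B\in\CC[\zeta^2]((\hbar))[[T^c,s]]$.

This identity and its image under $\zeta\mapsto-\zeta$ form a linear system for $A$ and $B$ with determinant $-2y+O(\hbar)$.
Solving it we see that $A$ and $B$ are power series in $\hbar$,
and that each coefficient of $\hbar^k\zeta^r$ is a polynomial in $s$, $(1-T^c_1)^{\pm1/3}$, $T^c_2,T^c_3,\dots$
We have just shown that these polynomials vanish for $r<0$.
So we can substitute the actual values of~$T^c$.
\end{proof}

\subsection{Computation of the Intersection Numbers}

The vector $e_a\psi^d$ is invariant if and only if $md+a+1$ is even. Only such vectors have non-zero intersection numbers.
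Let $\bt=\sum t_{d,a}e_a\psi^d$ be the general invariant vector, and put
\[
  F_\pm(\bt)=\sum_{g\ge-1}\ \sum_{n\ge1}\frac{(\pm\hbar)^{g-1}}{n!}\,\langle\bt,\dots,\bt\rangle_g .
\]
We can now prove the analogue of Witten's conjecture.

\begin{thm}\label{thm-main}
Let $m\ge3$ be odd and $N\ge1$. Let $\pp_k=z_1^{-k}+\dots+z_N^{-k}$ and
\begin{equation}\label{eq-times}
  t_{d,a}=-2\hbar\,\pp_{md+a+1}\prod_{r=0}^{d-1}\Big(r+\frac{a+1}m\Big).
\end{equation}
Then, with the series $\varphi_k$ for $W=z^m$ and with $1\le i,j\le N$,
\[
  \exp F_+=\frac{\det\big(\varphi_{2j-1}(z_i)\big)}{\det\big(z_i^{2j-1}\big)},\qquad
  \exp F_-=\frac{\det\big(\varphi_{2j-2}(z_i)\big)}{\det\big(z_i^{2j-2}\big)}.
\]
\end{thm}

\begin{proof}
We first compute the generating functions $F^\la_\pm$ of $\La^\la$ for $\la\ne0$.
Put $\delta=1$ for $F_+$ and $\delta=0$ for $F_-$.
In each term of $R\,C_fT\omega$ the number of crosscap nodes has the parity of $g-1$.
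So by Theorem~\ref{thm-graphs} both functions are sums over graphs, with $f=(\delta-\frac12)\cL(1/z)$.

\smallskip
{\it Step 1. Summation over graphs.}
Choose a set $C$ of critical points that contains one point of each pair $\pm c$.
An invariant vector $s$ is determined by its coordinates $s_c$, $c\in C$.
We express the contribution of each vertex through the intersection numbers of $T\omega$.
These are half of those of the orientable part, so their partition function at $\hbar s$ is $\prod_{c\in C}Z_c(s_c)$.
After this normalisation a crosscap node inserts $f$, and an edge inserts twice the invariant part of $E$.
By Proposition~\ref{prop-R} and \eqref{eq-parts} the latter is
\[
  E^+=(1\otimes(1+\Theta))E=(\cL\otimes\cL)(\dd_z\dd_{z'}G),\qquad G=G_0+\log(z+z'),
\]
in the coordinates indexed by $C$. Wick's formula gives
\begin{equation}\label{eq-wick}
  \exp F_\pm^\la(\hbar Rs)=\frac{\cZ(s+f)}{\cZ(f)},\qquad
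  \cZ(s)=e^{E^+(\dd_s,\dd_s)/2}\prod_{c\in C}Z_c(s_c).
\end{equation}
Each coefficient of $\cZ$ as a series in $\hbar$ is a polynomial in finitely many coordinates. Put
\[
  s=\sum_i\cL\Big(\frac{2z}{z^2-z_i^2}\Big),\qquad
  \Phi(z_1,\dots,z_N)=\cZ(s+f)\prod_iz_i^\delta\prod_{i<j}(z_j^2-z_i^2).
\]
The coordinates of $s$ are even rational functions of the $z_i$.
They have poles only at the critical points, and the $i$-th summand vanishes at $z_i=\infty$.

\smallskip
{\it Step 2. Behaviour at a critical point.}
Fix general $z_2,\dots,z_N$. Let $z_1$ be near $c\in C$, with coordinate $\zeta$. We claim that $\zeta_z^{-1/2}\Phi\in\cA_c$.

We regard $[\zeta]$ as a multiple of $\hat1_c$ and apply $\Xi$ to the coordinate $s_c$.
By the definitions, $\Xi(\cL(\phi'))$ is the odd part of $\phi(z_1)$. We have
\[
  s+f=s'+\sigma-[\zeta],
\]
where
\[
  s'=f+\sum_{i>1}\cL\Big(\frac{2z}{z^2-z_i^2}\Big),\qquad\sigma=\cL\big(\dd_zG(z,z_1)\big).
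\]
The vector $\sigma$ is regular in $\zeta$. Its odd part $\sigma_{\rm odd}$ is the contraction of $E^+$ with $\Xi$.
For a variable vector $r$ we therefore have
\[
  e^{E^+(\dd_r,\dd_r)/2}\Big(e^{\Xi(r)}\prod_{c'\in C}Z_{c'}\big((r-[\zeta])_{c'}\big)\Big)
  =e^{\Xi(r)+E^+(\Xi,\Xi)/2}\,\cZ(r+\sigma_{\rm odd}-[\zeta]).
\]
By Lemma~\ref{lem-local} the left-hand side is a combination of $\alpha_0(y)$ and $\alpha_1(y)$
with coefficients in $\CC[r][[\zeta^2,\hbar]]$.
We substitute $r=s'+\sigma_{\rm even}$, which is a series in~$\zeta^2$.
Since $E^+(\Xi,\Xi)$ is even, we obtain
\[
  e^{\Xi(s')+\Xi(\sigma_{\rm even})}\,\cZ(s+f)\in\cA_c .
\]
The function $G$ is symmetric, so $\Xi(\sigma_{\rm even})$ is the odd part of $\frac12G(z_1,z_1)=\frac12\log(2z_1/\zeta_z)$.
The term $\Xi(s')$ is the odd part of $(\delta-\frac12)\log z_1+\sum_{i>1}\log(z_1^2-z_i^2)$.
Up to an even unit the exponential is thus $\zeta_z^{-1/2}z_1^\delta\prod_{i>1}(z_1^2-z_i^2)$. This proves the claim.

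\smallskip
{\it Step 3. The determinant.}
Let $\cH$ be the $\CC[[\hbar]]$-module of series $\phi=\sum\hbar^k\phi_k(z)$ with the following properties:
\begin{enumerate}[$\bullet$]
\item each $\phi_k$ is rational, has the parity of $\delta$, and has finite poles only at critical points,
\item $\phi_k=O(z^{2N-2+\delta})$ at infinity,
\item $\zeta_z^{-1/2}\phi\in\cA_c$ for all $c\in C$.
\end{enumerate}
By Lemma~\ref{lem-local} it contains $\varphi_{2j-2+\delta}$ for $j=1,\dots,N$.
If $\phi\in\cH$, then $\phi_0$ has no finite poles, so it is a combination of the monomials $z^{2j-2+\delta}$.
Subtracting the same combination of the $\varphi_{2j-2+\delta}$ and dividing by $\hbar$ we stay in $\cH$.
So these $N$ series form a basis of $\cH$.

The series $\Phi$ is antisymmetric and belongs to $\cH$ in each variable.
It is therefore a multiple of $\det(\varphi_{2j-2+\delta}(z_i))$.
Letting the $z_i$ tend to infinity we find that the factor is $\cZ(f)$.
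By \eqref{eq-wick},
\begin{equation}\label{eq-deformed}
  \exp F^\la_\pm(\hbar Rs)=\frac{\det\big(\varphi_{2j-2+\delta}(z_i)\big)}{\det\big(z_i^{2j-2+\delta}\big)}.
\end{equation}

\smallskip
{\it Step 4. The limit.}
At infinity $Rs=-2\sum_{k\ \rm even}\pp_k\,v_{k-1}$, where $v_k=R\cL(z^k)$.
We have $v_a=e_a$ for $a\le m-2$, and \eqref{eq-parts} gives
\[
  mv_{k+m-1}=k\psi\,v_{k-1}-\la v_k.
\]
So the $v_k$ are polynomials in $\psi$ and $\la$.
Hence both sides of \eqref{eq-deformed} are series in $\hbar$ and the $1/z_i$ whose coefficients are polynomials in $\la$.
We put $\la=0$. The recursion for $v_k$ then turns $\bt=\hbar Rs$ into \eqref{eq-times}.
\end{proof}

\begin{rem}
As $N$ is arbitrary, the theorem determines all intersection numbers.
Let the matrix $Z$ have the eigenvalues $\pm z_1,\dots,\pm z_N$.
By the Harish-Chandra formula, the two quotients of determinants are the expansions at $Y=Z$, normalised to begin with $1$,
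of the integral \eqref{eq-matrix} and of the same integral over $\mathfrak{so}(2N)$; see \cite[Appendix B]{BH1} and \cite{BH2}.
\end{rem}

\begin{thm}\label{thm-cor}
Let $m\ge3$ be odd.
\begin{enumerate}[1)]
\item Put $\pp_{2j}=jT_j$ in \eqref{eq-times}.
Then $\exp F_+$ and $\exp F_-$ are tau functions of the $m$-th Gelfand--Dickey hierarchy in the times $T_1,T_2,\dots$
\item Non-orientable surfaces with an even number of crosscaps contribute zero to every intersection number.
\end{enumerate}
\end{thm}

\begin{proof}
1) With $x=z^2$ we have $z^{-\delta}\varphi_{2j-2+\delta}=x^{j-1}(1+O(1/x))$.
For any sequence of series of this form, the quotient of determinants is a tau function of the KP hierarchy
in the times $T_j=\frac1j\sum_ix_i^{-j}$, see \cite[Section 4]{Ko}.
Since $a\le m-2$, the times $T_j$ with $m\mid j$ do not occur in \eqref{eq-times}.
This is the reduction to the $m$-th Gelfand--Dickey hierarchy.

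2) Let $F_\Omega=\sum\frac{\hbar^{2h-2}}{n!}\int\Omega_{h,n}(\bt,\dots,\bt)$.
Repeat the proof of Theorem~\ref{thm-main} with all critical points, with $f=0$ and with $z-z'$ in place of $z^2-z'^2$.
We recover the known formula \cite{AvM,FSZ}
\[
  \exp F_\Omega=\det\big(\varphi_{j-1}(z_i)\big)\big/\det\big(z_i^{j-1}\big),
\]
in which all $t_{d,a}$ are given by half of the right-hand side of \eqref{eq-times}.
We apply it to the $2N$ points $\pm z_1,\dots,\pm z_N$.
Both determinants factorise into an even and an odd part, so $F_\Omega=F_++F_-$ on invariant vectors.
The doublets contribute $F_\Omega/2$ to each of $F_\pm$, and the terms of even genus cancel.
So the total contribution of the connected curves of odd genus is zero.
\end{proof}

\begin{rem}
For $m=3$ the expansions begin with
\[
  F_\pm=\hbar\Big(-\frac{\pp_4}{36}\pm\frac{\pp_2^2}6\Big)
  +\hbar^2\Big(\frac{\pp_4^2}{108}-\frac{\pp_2^4}{27}\mp\frac{\pp_4\pp_2^2}9\mp\frac{5\pp_8}{108}\Big)+O(\hbar^3).
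\]
At $\hbar=-\frac12$ the series $F_-$ is the free energy computed in \cite[Section 4]{BH1}.
We read off $\langle e_1,e_1\rangle_0=1/12$ for the projective plane, in agreement with Lemma~\ref{lem-plane},
and $\langle e_1\psi^2\rangle_2=1/48$ for the surface with three crosscaps.
\end{rem}

\begin{thebibliography}{ABDKS}

\bibitem[AJ]{AJ} D.~Abramovich, T.~Jarvis, \emph{Moduli of twisted spin curves}, Proc. Amer. Math. Soc. \textbf{131} (2003).

\bibitem[AvM]{AvM} M.~Adler, P.~van Moerbeke, \emph{A matrix integral solution to two-dimensional $W_p$-gravity}, Comm. Math. Phys. \textbf{147} (1992).

\bibitem[ABDKS]{ABDKS} A.~Alexandrov, B.~Bychkov, P.~Dunin-Barkowski, M.~Kazarian, S.~Shadrin, \emph{Any topological recursion on a rational spectral curve is KP integrable}, preprint (2024).

\bibitem[BH1]{BH1} E.~Br\'ezin, S.~Hikami, \emph{Intersection numbers from the antisymmetric Gaussian matrix model}, arXiv:0804.4531.

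\bibitem[BH2]{BH2} E.~Br\'ezin, S.~Hikami, \emph{Random matrix, singularities and open/close intersection numbers}, arXiv:1502.01416.

\bibitem[BCT]{BCT} A.~Buryak, E.~Clader, R.~Tessler, \emph{Open $r$-spin theory I, II}, arXiv:2003.01082, arXiv:1809.02536.

\bibitem[CCGG]{CCGG} S.~Charbonnier, N.~K.~Chidambaram, E.~Garcia-Failde, A.~Giacchetto, \emph{Shifted Witten classes and topological recursion}, arXiv:2203.16523.

\bibitem[CFU]{CFU} C.~Chester, B.~Friedman, F.~Ursell, \emph{An extension of the method of steepest descents}, Proc. Cambridge Philos. Soc. \textbf{53} (1957).

\bibitem[CGGO]{CGGO} N.~K.~Chidambaram, E.~Garcia-Failde, A.~Giacchetto, K.~Osuga, \emph{Refined lattice point counting on the moduli space of Klein surfaces}, arXiv:2605.09526.

\bibitem[Ch]{Ch} A.~Chiodo, \emph{The Witten top Chern class via $K$-theory}, J. Algebraic Geom. \textbf{15} (2006).

\bibitem[E]{E} B.~Eynard, \emph{Invariants of spectral curves and intersection theory of moduli spaces of complex curves}, Commun. Number Theory Phys. \textbf{8} (2014).

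\bibitem[FSZ]{FSZ} C.~Faber, S.~Shadrin, D.~Zvonkine, \emph{Tautological relations and the $r$-spin Witten conjecture}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{43} (2010).

\bibitem[FJR]{FJR} H.~Fan, T.~Jarvis, Y.~Ruan, \emph{The Witten equation, mirror symmetry, and quantum singularity theory}, Ann. of Math. \textbf{178} (2013).

\bibitem[GZ]{GZ} P.~Georgieva, A.~Zinger, \emph{Real Gromov--Witten theory in all genera and real enumerative geometry: construction}, Ann. of Math. \textbf{188} (2018).

\bibitem[Gi]{Gi} A.~Givental, \emph{$A_{n-1}$ singularities and $n$KdV hierarchies}, Mosc. Math. J. \textbf{3} (2003).

\bibitem[Ha]{Ha} J.~Harer, \emph{Stability of the homology of the mapping class groups of orientable surfaces}, Ann. of Math. \textbf{121} (1985).

\bibitem[KS]{KS} V.~Kac, A.~Schwarz, \emph{Geometric interpretation of the partition function of 2D gravity}, Phys. Lett. B \textbf{257} (1991).

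\bibitem[Ko]{Ko} M.~Kontsevich, \emph{Intersection theory on the moduli space of curves and the matrix Airy function}, Comm. Math. Phys. \textbf{147} (1992).

\bibitem[Lo]{Lo} E.~Looijenga, \emph{Stable cohomology of the mapping class group with symplectic coefficients and of the universal Abel--Jacobi map}, J. Algebraic Geom. \textbf{5} (1996).

\bibitem[MW]{MW} I.~Madsen, M.~Weiss, \emph{The stable moduli space of Riemann surfaces: Mumford's conjecture}, Ann. of Math. \textbf{165} (2007).

\bibitem[N]{N} S.~Natanzon, \emph{Moduli of Riemann surfaces, real algebraic curves, and their superanalogs}, Transl. Math. Monogr. \textbf{225}, Amer. Math. Soc., 2004.

\bibitem[NP]{NP} S.~Natanzon, A.~Pratoussevitch, \emph{Higher spin Klein surfaces}, Mosc. Math. J. \textbf{16} (2016).

\bibitem[No]{No} P.~Norbury, \emph{Lengths of geodesics on non-orientable hyperbolic surfaces}, arXiv:math/0612128.

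\bibitem[PPZ1]{PPZ} R.~Pandharipande, A.~Pixton, D.~Zvonkine, \emph{Relations on $\oM_{g,n}$ via $3$-spin structures}, arXiv:1303.1043.

\bibitem[PPZ2]{PPZ2} R.~Pandharipande, A.~Pixton, D.~Zvonkine, \emph{Tautological relations via $r$-spin structures}, arXiv:1607.00978.

\bibitem[Pa]{Pa} J.~Pardon, \emph{Enough vector bundles on orbispaces}, arXiv:1906.05816.

\bibitem[Po]{Po} A.~Polishchuk, \emph{Witten's top Chern class on the moduli space of higher spin curves}, in: Frobenius manifolds, Vieweg, 2004.

\bibitem[PV]{PV} A.~Polishchuk, A.~Vaintrob, \emph{Algebraic construction of Witten's top Chern class}, Contemp. Math. \textbf{276} (2001).

\bibitem[St]{St} D.~Stanford, \emph{A Mirzakhani recursion for non-orientable surfaces}, arXiv:2303.04049.

\bibitem[Te]{Te} C.~Teleman, \emph{The structure of 2D semi-simple field theories}, Invent. Math. \textbf{188} (2012).

\bibitem[TZ]{TZ} R.~Tessler, Y.~Zhao, \emph{Genus-one open $r$-spin theory and the Gelfand--Dikii wave function}, arXiv:2601.04114.

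\bibitem[W]{W} E.~Witten, \emph{Algebraic geometry associated with matrix models of two-dimensional gravity}, in: Topological methods in modern mathematics, Publish or Perish, 1993.

\end{thebibliography}

\end{document}
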